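\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,slashed}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{Growth estimates for gauge sets in quenched QED}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Feynman graphs of quantum electrodynamics without electron loops fall into gauge invariant classes called gauge sets. Cvitanovi\'c proposed in 1977 that cancellations inside each class remove the factorial growth which comes from the number of graphs. We show that this is false for the mass anomalous dimension in four dimensions.

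Let $\gamma_n(\alpha/\pi)^n$ be the contribution of the gauge set consisting of all $n!$ crossed ladders. We prove that the radius of convergence of $\sum\gamma_nx^n/n!$ is exactly
\[
 R=\inf_A\ \frac1{8\pi^2}\int\sum_{\mu,\nu}|\partial_\mu A_\nu-\partial_\nu A_\mu|^2,
\]
where $A$ runs over the complex vector potentials for which the massless Dirac operator has a zero mode. We also prove $1/4\le R\le24$, so the series diverges factorially.

Finally, for two species of fermion, we show that the complete quenched series diverges factorially for almost all values of the charges.
\end{abstract}

\section{Introduction}

Dyson-Schwinger equations transfer the question of how fast a perturbation series grows from the Green functions to the primitive graphs. In this way Yeats \cite{Y} and Kreimer and Yeats \cite{KY} found the Borel radius of the anomalous dimension, assuming that a modified series of primitives has nonnegative coefficients and known growth. In a gauge theory with fermions neither assumption is available. The graphs have both signs and cancel heavily, and, as noted in \cite[Section 2.1]{Y}, even the divergence of the series is disputed.

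The dispute concerns quenched QED, that is, QED without electron loops. A quenched vertex graph lies in the \emph{gauge set} $(k,m,m')$ if $k$ photons cross the external vertex, $m$ begin and end on the incoming leg, and $m'$ begin and end on the outgoing leg. There are only $O(n^2)$ gauge sets at $n$ loops. Cvitanovi\'c \cite{C} proposed that large orders should be estimated by counting gauge sets instead of graphs, and conjectured that the quenched series for the magnetic moment converges. Dunne and Schubert \cite{DS} extended the conjecture to all on-shell amplitudes. Dyson's argument and the bubble chains of \cite{La} both need electron loops, and the question has remained open \cite{HMS,HRS}.

The gauge sets of the magnetic moment are known numerically through five loops \cite{V}. For the quenched mass anomalous dimension a variational approximation gives a nonzero radius of convergence \cite{ARS}. On the other side, the saddle point calculations of Itzykson, Parisi, and Zuber \cite{IPZ} and of Bogomolny and Kubyshin \cite{BK} predict factorial growth, governed by the zeros of the Dirac determinant. These calculations are not proofs. The rigorous results that we know of are upper bounds: $C^nn!$ for QED \cite{FHRW}, and the Lipatov bound for $\phi^4$ \cite{MNRS}.

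Our purpose is to determine the growth of one infinite family of gauge sets. We take the sets $(n,0,0)$, the crossed ladders, at the vertex of the mass operator $\bar\psi\psi$. Their contributions $\gamma_n$ to the anomalous dimension are pure numbers, independent of the gauge for $n\ge2$. We prove
\begin{equation}\label{main}
 \limsup_{n\to\infty}\left(\frac{|\gamma_n|}{n!}\right)^{1/n}=\frac1R,\qquad \frac14\le R\le24,
\end{equation}
with $R$ as in the abstract. So gauge invariance does not remove factorial growth in quenched QED, and the rate of growth is set by the least action of a zero mode. Our argument uses the scalar vertex in an essential way. It does not decide the conjecture for the magnetic moment, nor the convergence of the sum of all gauge sets when the charges are equal.

Section \ref{background} gives the definitions and the observation on which everything rests: the sum of all crossed ladders is a square. Section \ref{dse} estimates the primitives and solves the Dyson-Schwinger equation. Extracting the anomalous dimension destroys positivity, and Section \ref{reduction} shows that it nevertheless cannot reduce the growth.

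Section \ref{radius} proves that the Borel radius is $R$ (Theorem \ref{mainthm}). One inequality comes from testing the square against a zero mode. The other is a mean field estimate. Section \ref{explicit} gives a zero mode in closed form and the numerical bounds in \eqref{main}. Section \ref{complete} turns to the complete quenched series and proves that it diverges for almost all charges (Theorem \ref{generic}).

\section{Background}\label{background}

\subsection{Series}

\begin{definition}
The \emph{growth rate} of $f=\sum f_nx^n$ is $\gr f=\limsup(|f_n|/n!)^{1/n}$. It is the reciprocal of the radius of convergence of $\sum f_nx^n/n!$. We say that $f$ \emph{diverges factorially} if $\gr f>0$.
\end{definition}

We write $[x^n]f=f_n$. The letters $C$ and $c$ denote positive constants which do not depend on the loop number or on the graph, and which may change from line to line.

\begin{lemma}\label{series}
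Suppose $f_0=0$ and $|f_n|\le M\kappa^nn!$. Then
\begin{align}
 |[x^n]f^r|&\le(4M)^r\kappa^n(n-r+1)! &&(1\le r\le n),\label{power}\\
 (n-j)!\,|[x^j]e^{Lf}|&\le j\kappa^j\,n!\,e^{4eML/n} &&(1\le j\le n,\ L\ge0).\label{exp}
\end{align}
Substituting $f$ into a convergent power series gives a series of growth rate at most $\kappa$.
\end{lemma}

\begin{proof}
The first bound follows by induction from $\sum_{j=1}^{m-1}j!(m-j)!\le4(m-1)!$. For the second, expand the exponential and use $(n-j)!(j-r+1)!\le j(n-r)!\le j\,n!\,(e/n)^r$. For the last statement use $(n-r+1)!\le n\cdot n!/r!$.
\end{proof}

\subsection{Crossed ladders}

We work in Euclidean $\RR^4$ with a massless electron, hermitian Dirac matrices $\Gamma_\mu$, and $S(Q)=\slashed Q/Q^2$. The coupling is $x=\alpha/\pi=e^2/4\pi^2$. We use Feynman gauge, a photon mass $\lambda$, and a Pauli-Villars cutoff $\Lambda$, so the photon propagator is
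\[
 \frac1{k^2+\lambda^2}-\frac1{k^2+\Lambda^2}=\int_{\log\lambda}^{\log\Lambda}h_t(k)\,dt,
 \qquad h_t(k)=\frac{2e^{2t}}{(k^2+e^{2t})^2}.
\]
Call $t$ the \emph{scale} of the photon. For $n$ photons put $d\nu=\prod_i h_{t_i}(k_i)\,d^4k_i\,dt_i/4\pi^2$.

An electron of momentum $q$ which absorbs these photons in the order $\sigma\in S_n$ contributes
\[
 g^\sigma(q;k)=S(Q^\sigma_n)\Gamma_{\mu_{\sigma(n)}}\cdots S(Q^\sigma_1)\Gamma_{\mu_{\sigma(1)}},
 \qquad Q^\sigma_j=q+k_{\sigma(1)}+\dots+k_{\sigma(j)}.
\]
We omit $\sigma$ when it is the identity. In the \emph{crossed ladder} $\sigma$ the photons meet one leg in their natural order and the other leg in the order $\sigma$. At the scalar vertex, with no momentum transfer, its integrand is
\[
 I_\sigma(q;k)=\frac14\sum_\mu\tr\big((g^\sigma)^*g\big),\qquad
 |I_\sigma|\le\bar I_\sigma:=4^n\prod_{j=1}^n\frac1{|Q_j||Q^\sigma_j|}.
\]

\begin{definition}
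For a bounded measurable function $a$ of compact support let
\[
 V[a]=1+\sum_{n\ge1}\sum_{\sigma\in S_n}\int I_\sigma(0;k)\prod_ia(t_i)\,d\nu,
\]
a formal series in $a$. Write $V(x,L)=V[x\one_{[0,L]}]=\sum V_n(L)x^n$.
\end{definition}

The integrals converge absolutely because $\int h_t(k)|q+k|^{-2}d^4k\le C$. The measure $I_\sigma\,d\nu$ is unchanged if all momenta are multiplied by $e^s$ and all scales are translated by $s$. Hence $V(x,L)$ is the vertex function of the gauge sets $(n,0,0)$ at zero momentum, with $L=\log(\Lambda/\lambda)$. Their \emph{anomalous dimension} is
\[
 \gamma(x)=\sum_{n\ge1}\gamma_nx^n=\lim_{L\to\infty}L^{-1}\log V(x,L),
\]
the limit being taken coefficient by coefficient. Proposition \ref{anom} shows that it exists. At one loop $\gamma_1=2$.

\begin{lemma}\label{square}
Let $\Psi(q;k)=\sum_{\sigma\in S_n}g^\sigma(q;k)$. The symmetrization of $\sum_\sigma I_\sigma$ in the $n$ photons is
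\[
 \frac1{4\,n!}\sum_\mu\tr(\Psi^*\Psi)\ge0.
\]
\end{lemma}

\begin{proof}
Expand the square and relabel the photons in each term.
\end{proof}

In particular, restricting the scales to a symmetric subset can only decrease $V_n(L)$.

The identity $S(Q+k)\slashed kS(Q)=S(Q)-S(Q+k)$ telescopes to show that contracting $\Psi(0;k)$ with the momentum of one photon deletes that photon. Adding $(\zeta-1)k_\mu k_\nu/k^2$ to the numerator of the photon propagator therefore multiplies $V$ by $e^{(\zeta-1)xL/2}$. So only $\gamma_1$ depends on the gauge.

\subsection{Zero modes}

\begin{definition}
Let $\slashed p=-i\Gamma_\mu\partial_\mu$. A potential $A\in C_c^\infty(\RR^4;\CC^4)$ \emph{has a zero mode} if there is a smooth spinor $\psi\ne0$, tending to $0$ at infinity, with $(\slashed p-\slashed A)\psi=0$. Put
\[
 \|A\|^2=\frac1{4\pi^2}\int|\nabla A|^2,\qquad R=\inf\{\|A\|^2: A\text{ has a zero mode}\}.
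\]
\end{definition}

Complex gauge transformations of compact support preserve zero modes, and they can make the longitudinal part of $A$ arbitrarily small in this norm. So this $R$ is the one in the abstract. For real potentials in three dimensions, zero modes were found by Loss and Yau \cite{LY}.

\section{The Dyson-Schwinger equation}\label{dse}

\subsection{Primitives}

Call $\sigma\in S_n$ \emph{primitive} if $\sigma\{1,\dots,j\}\ne\{1,\dots,j\}$ for $0<j<n$. These are the crossed ladders without vertex subgraphs. Every permutation is uniquely a concatenation of primitive ones.

Integrate the matrix $\sum_\mu(g^\sigma)^*g$ over the photon momenta, at fixed scales, against a function of $|Q_n|$. The result is an even element of the Clifford algebra which is invariant under the reflections fixing $q$, so it is a scalar. Thus the traces factor over concatenations.

For $\xi=\log|q|$ let $F_\sigma(\xi;d\xi',dt)$ be the image of $I_\sigma(q;k)\,d\nu$ under $(k,t)\mapsto(\log|Q_n|,t)$. The case $q=0$ is $\xi=-\infty$. Integrate against $\prod a(t_i)$ and sum over primitive $\sigma$. This gives a kernel $F(\xi;d\xi')$ and a measure $F_\infty(d\xi')=F(-\infty;d\xi')$. The vertex function $w(\xi)$ satisfies the linear Dyson-Schwinger equation
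\begin{equation}\label{eq:dse}
 w=1+Fw,\qquad V[a]=1+F_\infty w.
\end{equation}

We will meet measures which are invariant under translating all coordinates simultaneously. The \emph{mass} of such a measure is the measure of the set where a chosen coordinate lies in $[0,1]$. It does not depend on the choice.

\begin{lemma}\label{prim}
Let $D$ be the diameter of $\{\xi',t_1,\dots,t_n\}$ and let
\[
 E_\sigma(\xi;\cdot)=F_\sigma(\xi;\cdot)-\one_{\xi'>\xi}\,F_\sigma(-\infty;\cdot).
\]
For every primitive $\sigma\in S_n$, the measure $e^{cD}|F_\sigma(-\infty;\cdot)|$ has mass at most $C^n$, and
\[
 \int e^{c(D+|\xi'-\xi|)}|E_\sigma(\xi;d\xi',dt)|\le C^n.
\]
\end{lemma}

\begin{proof}
Put $\xi_j=\log|Q_j|$ and
\[
 \beta=\sum_{j=2}^n(\xi_{j-1}-\xi_j)_++\sum_{j=1}^n|t_j-\xi_j|.
\]
Define $\xi_j^\sigma$ and $\beta^\sigma$ likewise for the order $\sigma$. Let $\Delta\ge D$ be the diameter of the set of all $t_j,\xi_j,\xi^\sigma_j$ with $1\le j\le n$.

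We have $\sum_j(t_j-t_{j+1})_+\le2\beta$, and similarly for the other order. If $\min t_j\le s<\max t_j$, then by primitivity $\{j:t_j\le s\}$ is not an initial segment in both orders. So in one of them two consecutive scales descend across $s$. Integrating over $s$ bounds the diameter of the $t_j$ by $2(\beta+\beta^\sigma)$. Hence
\begin{equation}\label{diam}
 \Delta\le4(\beta+\beta^\sigma).
\end{equation}

For one rung, with $Q'=Q+k$, $\xi=\log|Q|$, $\xi'=\log|Q'|$, and $0<\delta\le1/2$,
\[
 \int\frac{h_t(k)}{|Q'|^2}\exp\Big(\tfrac12(\xi-\xi')_++\tfrac12|t-\xi'|-\delta(\xi'-\xi)\Big)\,dt\,d^4k\le C_\delta.
\]
Indeed, take $|Q|=1$ and integrate over $t$. What remains is $O(|Q'|^{-3-\delta})$ near $Q'=0$, is $O(|k|^{-5/2})$ near $k=0$, and is $O(|k|^{-4-\delta})$ at infinity. Apply Cauchy-Schwarz to separate the two legs in $\bar I_\sigma$, and integrate rung by rung. Since $\xi_n=\xi_n^\sigma$, \eqref{diam} gives
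\begin{equation}\label{boundq}
 \int\bar I_\sigma(q;k)\,e^{\Delta/16-\delta\xi_n}\,d\nu\le C_\delta^n\qquad(|q|=1).
\end{equation}
For $q=0$ the first rung, weighted by $e^{|t_1-\xi_1|/2}$, has finite mass. Treat the other rungs as before with $\delta=1/32$, and use $\xi_n-\xi_1\le\Delta$ and $\xi_n-\xi_1^\sigma\le\Delta$. We get
\begin{equation}\label{bound0}
 \int_{\xi_n\in[0,1]}\bar I_\sigma(0;k)\,e^{\Delta/32}\,d\nu\le C^n.
\end{equation}
This is the first claim.

For the second take $|q|=1$ and $c=1/160$. The region $\xi_n\le0$ is covered by \eqref{boundq} with $\delta=1/2$. For $\xi_n>0$, use $Q_1,\dots,Q_n$ and $t$ as the variables in both terms of $E_\sigma$. The two integrands then differ only by a shift by $\pm q$ in $k_1$ and in some of the $Q^\sigma_j$.

Suppose that all the $t_j,\xi_j,\xi^\sigma_j$ of the term with $q=0$ are at least $\xi_n/2+1$. Then each shift changes its factor by a relative amount $O(e^{-\xi_n/2})$; for $k_1$ this follows from $|\nabla\log h_t|\le2e^{-t}$. The integrands differ by at most $C^ne^{-\xi_n/2}$ times the majorant at $q=0$, and \eqref{bound0} applies on each unit interval of $\xi_n$.

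Otherwise $\xi_n\le2\Delta+4$ in both terms, so $e^{c(D+\xi_n)}\le Ce^{\Delta/32-c\xi_n}$. We then bound the two terms separately, by \eqref{boundq} with $\delta=c$ and by \eqref{bound0}.
\end{proof}

\subsection{The logarithm of the vertex function}

\begin{prop}\label{cluster}
There are translation invariant signed measures $u_n$ on $\RR^n$ such that
\[
 \log V[a]=\sum_{n\ge1}\int\prod_ia(t_i)\,u_n(dt),
\]
and such that $e^{cd}|u_n|$ has mass at most $C^nn!$, where $d=\max t_i-\min t_i$.
\end{prop}

\begin{proof}
Let $E$ be formed from the $E_\sigma$ as $F$ is formed from the $F_\sigma$. Define
\[
 B(d\xi,d\xi')=F_\infty(d\xi)\,(1-E)^{-1}(\xi;d\xi'),
\]
and call a term of $B$ a \emph{block}. Keep the photon scales as variables, and let $D$ now be the diameter of $\xi,\xi'$ and all scales of the block. There are at most $n!$ primitives with $n$ photons and at most $2^n$ compositions of $n$. So by Lemma \ref{prim} the $n$-photon part of $e^{cD}|B|$ has mass at most $C^nn!$.

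Substituting the definition of $E$ into \eqref{eq:dse} gives
\[
 W:=V[a]-1=\sum_{r\ge1}\int\prod_{i=1}^rB(d\xi_i,d\xi_i')\prod_{i=1}^{r-1}\one_{\xi_{i+1}>\xi'_i}.
\]
Close the chains into cycles by setting $\xi_{r+1}=\xi_1$, and let
\[
 \Phi(s)=\sum_{r\ge1}\frac1r\int\prod_{i=1}^rB(d\xi_i,d\xi_i')\big(\one_{\xi_{i+1}>\xi'_i}-s\big).
\]
For $a$ of compact support each coefficient is a finite integral. Differentiation opens the cycle, and each remaining factor $-s$ cuts the chain. Hence $\Phi'(s)=-W/(1+sW)$, and
\begin{equation}\label{jost}
 \log V[a]=\Phi(0)-\Phi(1).
\end{equation}
This is a formal version of the determinant formula of Jost and Pais \cite{JP}. It defines the $u_n$.

In $\Phi(0)$ all gaps $\xi_{i+1}-\xi_i'$ are positive, and in $\Phi(1)$ all are nonpositive. Their sum is $Y=\sum_i(\xi_i-\xi_i')$, and $|Y|\le\sum D_i$. So in both cases $d\le2\sum D_i$. With the blocks given up to translation, integrating over the gaps gives the volume
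\[
 \frac{|Y|^{r-1}}{(r-1)!}\le(2/c)^{r-1}e^{c\sum D_i/2}.
\]
Summing over the compositions of $n$ proves the bound, with $c/4$ in place of $c$.
\end{proof}

The Mellin transform of the primitives is
\[
 \widehat F(x,\rho)=\sum_{n\ge1}x^n\sum_{\sigma\in S_n\text{ primitive}}\int e^{-\rho(\xi'-\xi)}F_\sigma(\xi;d\xi',dt),
 \qquad 0<\operatorname{Re}\rho<c.
\]
Define $\widehat E$ in the same way, and let $P(x)$ be the generating series of the masses of the $F_\sigma(-\infty;\cdot)$. Then $\widehat F=P/\rho+\widehat E$. By Lemma \ref{prim} the coefficients of
\begin{equation}\label{G}
 G(x,\rho):=\rho\widehat F=P+\rho\widehat E=\sum_nG_n(\rho)x^n
\end{equation}
are holomorphic on a fixed disc about $\rho=0$, and $|G_n(\rho)|\le C^nn!$ there.

\begin{prop}\label{anom}
There is a series $b(x)$ such that
\[
 \big|[x^n]\big(\log V(x,L)-b(x)-L\gamma(x)\big)\big|\le C^nn!\,e^{-cL},\qquad|b_n|,|\gamma_n|\le C^nn!.
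\]
Moreover $\gamma(x)=G(x,\gamma(x))$.
\end{prop}

\begin{proof}
The coefficient of $x^n$ in $\log V(x,L)$ is the mass of $(L-d)_+u_n$. Write $(L-d)_+=L-d+(d-L)_+$ and apply Proposition \ref{cluster}. This proves the estimates, and shows that $\gamma_n$ is the mass of $u_n$.

Take $a=x$. For $Y>0$ only $\Phi(0)$ contributes to \eqref{jost}, and for $Y\le0$ only $\Phi(1)$ does. In both cases the gap integration, with its sign, gives $Y^{r-1}/(r-1)!$. The mass of $e^{\rho(\xi-\xi')}B$ is $\widehat B=P/(1-\widehat E)$, so
\[
 \gamma=\sum_{r\ge1}\frac1{r!}\,\partial_\rho^{r-1}\widehat B(x,\rho)^r\Big|_{\rho=0}.
\]
By Lagrange inversion $\gamma=\widehat B(x,\gamma)$, which rearranges to $\gamma=G(x,\gamma)$.
\end{proof}

Thus $\gamma$ is the usual scaling solution of the linear Dyson-Schwinger equation, in which no cutoff appears.

\section{Reduction to a fixed cutoff}\label{reduction}

The coefficients of $V$ are nonnegative, but a priori all their growth could sit in $b$, that is, at the two ends of the interval of scales. The idea of this section is that a large cluster of photons which fits at an end also fits at many places in the middle.

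\begin{prop}\label{fixed}
For every $L_0>0$ we have $\gr V(\cdot,L_0)\le\gr\gamma$.
\end{prop}

\begin{proof}
Fix $\kappa>\kappa_1>\gr\gamma$. Put $Z=e^b$ and $\widetilde V(x,L)=Z(x)e^{L\gamma(x)}$. We consider orders $N-i$ with $i$ fixed and $N\to\infty$, and lengths which are fixed multiples of $\ell=\tau N$.

First we choose $\tau$. If $f$ has nonnegative coefficients and $0\le\epsilon\le1$, then $e^{f+\epsilon f}-e^f$ is bounded coefficientwise by $\epsilon e^{2f}$. So by \eqref{exp}, an error $O(N)C^nn!\,e^{-c\ell}$ in the coefficients of an exponent with coefficients $O(N)C^nn!$ produces an error $O(NC^NN!\,e^{-c\tau N})$ at order $N-i$. Here $C$ and $c$ do not depend on the implied constants. Choose $\tau$ with $Ce^{-c\tau}<\kappa$. Such errors are then exponentially small compared with $\kappa^NN!$, and we call them negligible. By Proposition \ref{anom}, $V_{N-i}(M\ell)-\widetilde V_{N-i}(M\ell)$ is negligible for each fixed $M\ge1$.

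Put $m_n=|Z_n|/(\kappa^nn!)$. If $m_0,\dots,m_n\le m$, then \eqref{exp} gives
\begin{equation}\label{dom}
 \big|Z_{n-j}\,[x^j]e^{L\gamma}\big|\le m\,\kappa^nn!\,(j+1)(\kappa_1/\kappa)^je^{CL/n}.
\end{equation}
If the $m_n$ are bounded, it follows that $0\le V_N(L_0)\le V_N(\ell)=O(\kappa^NN!)$, which is what we want.

Suppose they are unbounded. Let $N\to\infty$ through indices with $m_N=\max_{n\le N}m_n$. Passing to a subsequence, the limits
\[
 z_j=\lim\frac{(\kappa N)^jZ_{N-j}}{|Z_N|}
\]
exist, with $|z_j|\le1$ and $|z_0|=1$. Put $\phi(s)=\sum z_js^j/j!$ and $h=\gamma_1\tau/\kappa>0$. The coefficient $[x^j]e^{L\gamma}$ is a polynomial in $L$ with leading term $(\gamma_1L)^j/j!$. By \eqref{dom} and dominated convergence,
\begin{equation}\label{limit}
 \frac{(\kappa N)^i\,V_{N-i}(M\ell)}{|Z_N|}\longrightarrow\phi^{(i)}(Mh).
\end{equation}
In particular $\phi^{(i)}(h)\ge0$ for all $i$. As $\phi$ is entire and not identically zero, $\phi>0$ on $(h,\infty)$.

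Now fix integers $M\ge5$ and $J\ge0$. For $2\le j\le M-3$, consider the configurations of $N$ photons with $N-i$ scales in the window $[j\ell,(j+1)\ell]$ and the other $i$ scales in
\[
 [0,(j-1)\ell]\cup[(j+2)\ell,M\ell],
\]
where $i\le J$. Once $N>2J$ these sets are disjoint, up to null sets, for different $(j,i)$. By Lemma \ref{square} their total contribution is at most $V_N(M\ell)$.

The contribution of $(j,i)$ is $[x^{N-i}z^i]V[a]$, where $a=x$ on the window and $a=z$ on the two outer intervals. All three intervals have length at least $\ell$ and are separated by gaps of length $\ell$. By Propositions \ref{cluster} and \ref{anom}, up to a negligible error this contribution is
\[
 \widetilde V_{N-i}(\ell)\;[z^i]\exp\big(2b(z)+(M-3)\ell\gamma(z)\big).
\]
Divide by $|Z_N|$ and use \eqref{limit}. Then let $J\to\infty$. We obtain
\[
 \phi(Mh)\ge(M-4)\sum_{i\ge0}\phi^{(i)}(h)\frac{((M-3)h)^i}{i!}=(M-4)\,\phi((M-2)h).
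\]
So $\phi(Mh)$ grows faster than any exponential in $M$. This contradicts $|\phi(s)|\le e^{|s|}$.
\end{proof}

\section{The radius of convergence}\label{radius}

\subsection{The upper bound on the radius}

\begin{prop}\label{lower}
$\gr\gamma\ge1/R$.
\end{prop}

\begin{proof}
Take the scales in $[-L/2,L/2]$ and let $H_L(k)=\int_{-L/2}^{L/2}h_t(k)\,dt$. For a potential $A\in C^\infty_c$ put
\[
 \|A\|_L^2=\int\frac{|\widehat A(k)|^2}{H_L(k)}\,\frac{d^4k}{(2\pi)^6}.
\]
This tends to $\|A\|^2$ as $L\to\infty$. Let $T_A=\slashed p^{-1}\slashed A$, where $\slashed p^{-1}$ is convolution with the free propagator. Applied to the constant identity matrix,
\[
 (T_A^n1)(y)=\frac1{n!}\sum_\mu\int\Psi(0;k)\,e^{iQ_n\cdot y}\prod_i\widehat A_{\mu_i}(k_i)\frac{d^4k_i}{(2\pi)^4}.
\]
Lemma \ref{square} and Cauchy-Schwarz give, in the Hilbert-Schmidt norm of matrices,
\[
 \sup_y\|(T_A^n1)(y)\|^2\le\frac{4V_n(L)}{n!}\,\|A\|_L^{2n}.
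\]
Let $\kappa=\gr V(\cdot,L)$. If $\kappa\|A\|_L^2<1$, then $U_A=\sum_nT_A^n1$ converges uniformly in $y$ and is holomorphic along complex lines in $A$. It satisfies $U_A=1+T_AU_A$, so it is smooth and tends to $1$ at infinity.

Suppose $A$ has a zero mode $\psi$ and $\kappa\|A\|_L^2<1$. The conjugate potential $\bar A$ has the same norm. For any $A'\in C_c^\infty$, the derivative $U'$ of $U_{\bar A+sA'}$ at $s=0$ is $O(|y|^{-3})$ and satisfies
\[
 (\slashed p-\slashed A)^*U'=\slashed A'\,U_{\bar A},
\]
where $*$ is the formal adjoint. Pair with $\psi$ and integrate by parts to get $\int\psi^*\slashed A'U_{\bar A}=0$. As $A'$ is arbitrary, $\psi^*\Gamma_\mu U_{\bar A}=0$ everywhere. Near infinity $U_{\bar A}$ is invertible, so $\psi$ vanishes there.

Squaring the Dirac equation gives $|\nabla^2\psi|\le C(|\psi|+|\nabla\psi|)$ for the Laplacian $\nabla^2$. By Aronszajn's theorem \cite{A}, a smooth solution of this inequality which vanishes on an open set vanishes identically. This is a contradiction, so $\kappa\ge\|A\|_L^{-2}$. Now apply Proposition \ref{fixed}, let $L\to\infty$, and take the infimum over $A$.
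\end{proof}

\subsection{The ladder as an operator}

Fix $0<\rho<2$. Let $\HH=L^2(\RR^4,|Q|^{-\rho}d^4Q;\CC^4)$ be the electron space and $\hh=L^2(\RR^4;\CC^4)$ the photon space. Define $T:\HH\to\HH\otimes\hh$ by
\[
 (T\varphi)(Q;k,\mu)=\frac{S(Q)\Gamma_\mu\varphi(Q-k)}{2\pi|k|}.
\]
Let $X(x,\rho)=1+\sum X_n(\rho)x^n$, where
\[
 X_n(\rho)=\sum_{\sigma\in S_n}\int I_\sigma(q;k)\,|Q_n|^{-\rho}\,d\nu,\qquad|q|=1,
\]
and the scales run over all of $\RR$. The average of $|Q-q|^{-2}$ over the directions of $Q$ is $1/\max(Q^2,q^2)$. Hence
\begin{equation}\label{oneloop}
 \|T\|^2=X_1(\rho)=\frac4{\rho(2-\rho)}.
\end{equation}
Let $\Pi_n$ be the projection onto $\HH\otimes\Sym^n\hh$. By momentum conservation $(T^n)^*\Pi_nT^n$ is a multiplication operator, and as in Section \ref{dse} it is a scalar. So Lemma \ref{square} says
\begin{equation}\label{Xn}
 X_n(\rho)=n!\,\|\Pi_nT^n\|^2.
\end{equation}

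For $v\in\hh$ put $T(v)\varphi=\sum_\mu\int v_\mu(k)(T\varphi)(\,\cdot\,;k,\mu)\,d^4k$. Then $\|T(v)\|\le\|T\|\|v\|$. If $v(k)=|k|\widehat A(k)/(2\pi)^3$, then $\|v\|=\|A\|$, and $T(v)$ is $T_A$ in momentum space.

\begin{lemma}\label{classical}
\begin{enumerate}
\item $T(v)$ is compact. If it has the eigenvalue $1$, then $\|v\|^2\ge R$.
\item For $0<R'<R$ there is a $C$ such that $\|T(v)^m\|\le C(R')^{-m/2}$ for all $m$ and all $\|v\|\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varphi=\sum_l\varphi_l$ be a smooth Littlewood-Paley decomposition, with $\varphi_l$ at momenta of size $2^l$. Let $T'\varphi$ be the sum of the $T\varphi_l$, each restricted to $|k|,|Q|\in[2^{l-M},2^{l+M}]$. By the convergence of the integral in \eqref{oneloop}, $\eta=\|T-T'\|\to0$ as $M\to\infty$.

If $v$ has compact support away from $0$, then $T'(v)$ is Hilbert-Schmidt. So every $T(v)$ is compact. Suppose it has the eigenvalue $1$. Approximate $v$ by potentials $A_j\in C_c^\infty$. Then $T_{A_j}$ has an eigenvalue $\lambda_j\to1$. Its eigenfunction is smooth by ellipticity, and is $O(|y|^{-3})$ because $A_j$ has compact support. So $A_j/\lambda_j$ has a zero mode, and $\|v\|^2\ge R$.

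For the second part we use the compactness argument of \cite{Ge}. In position space, bound $\varphi_l$ in $L^\infty$ and the relevant part of the potential in $L^2$. This gives
\begin{equation}\label{refined}
 \|T(v)\varphi\|\le\|v\|\Big(\eta\|\varphi\|+C_M\sup_l2^{-l(2+\rho/2)}\|\varphi_l\|_\infty\Big).
\end{equation}
Suppose $\|v_j\|^2\le R'$, $\|\varphi^j\|=1$, and $(1-T(v_j))\varphi^j\to0$. For small $\eta$, \eqref{refined} shows that the supremum is bounded below. Translations and dilations act unitarily on $\HH$ and $\hh$ and preserve $T$. Using them we can arrange $|\varphi^j_0(y=0)|\ge c$. Pass to weak limits $v$ and $\varphi$. Then $\varphi\ne0$.

If $\chi\in\HH$ has compact support away from $0$, the map $v\mapsto T'(v)^*\chi$ is Hilbert-Schmidt. Hence $\langle\chi,T'(v_j)\varphi^j\rangle\to\langle\chi,T'(v)\varphi\rangle$. Letting $M\to\infty$ gives $T(v)\varphi=\varphi$, contrary to the first part.

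So $1-T(v)$ is bounded below uniformly for $\|v\|^2\le R'$. By compactness it is invertible, with uniformly bounded inverse. Cauchy's estimate for $z\mapsto(1-zT(v))^{-1}$ finishes the proof.
\end{proof}

Next we show that many photons in a symmetric state act like one classical potential. For a bounded operator $K:\HH\otimes\hh^{\otimes m}\to\HH$ let $|K|_N$ be the norm of $K\otimes1$ on $\HH\otimes\Sym^N\hh$, and put
\[
 |K|_\infty=\limsup_{N\to\infty}|K|_N,\qquad
 |K|_{\rm cl}=\sup_{\|v\|\le1}\|K(\,\cdot\otimes v^{\otimes m})\|.
\]
Both are seminorms bounded by $\|K\|$. The first step in the next proof is a form of the quantum de Finetti theorem, see \cite{LNR}. The localization is in the spirit of the treatment of the polaron in \cite{LT}.

\begin{lemma}\label{meanfield}
For $K=(T^m)^*$ we have $|K|_\infty\le|K|_{\rm cl}$.
\end{lemma}

\begin{proof}
First let $K$ be any compact operator. By approximation we may suppose that it involves only a subspace of $\hh$ of finite dimension $d$. On $\HH\otimes\Sym^N\hh$ it acts as $(N(N-1)\cdots(N-m+1))^{-1/2}$ times an operator-valued form of degree $m$ in the annihilation operators of these $d$ modes. The modes contain at most $N$ photons.

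In the Bargmann representation the adjoint of this form is multiplication by a polynomial, whose values on the unit sphere of $\CC^d$ have norm at most $|K|_{\rm cl}$. The squared Fock norm of a homogeneous polynomial of degree $j$ is $(j+d-1)!/(d-1)!$ times its mean square on the sphere. Hence
\[
 |K|_N^2\le\frac{(N+d)^m}{N(N-1)\cdots(N-m+1)}\,|K|_{\rm cl}^2,
\]
which proves the inequality for compact $K$.

We reduce to this case by using the following observation twice. Let $\theta_s$ and $\theta_s^+$ be families of self-adjoint contractions on $\HH$ with
\[
 \int\theta_s^2\,ds=M,\qquad\int(\theta^+_s)^2\,ds\le(1+\epsilon)M,\qquad\theta_sK=\theta_sK\theta_s^+.
\]
Suppose all the $\theta_sK$ are equivalent under unitaries of $\HH$ and $\hh$. Integrating $\|\theta_sK\Phi\|^2\le|\theta_0K|_N^2\|\theta_s^+\Phi\|^2$ over $s$ gives
\begin{equation}\label{localize}
 |K|_N^2\le(1+\epsilon)|\theta_0K|_N^2,\qquad\text{while}\qquad|\theta_0K|_{\rm cl}\le|K|_{\rm cl}.
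\end{equation}

Absorb the weight $|Q|^{-\rho}$, so that $\HH=L^2$. Then $K=(T^m)^*$ has the form
\[
 (K\Phi)(q)=\int\omega(q,k)\,\Phi(q+k_1+\dots+k_m,k)\,dk.
\]
Any operator of this form has norm at most $\sup_q\|\omega(q,\cdot)\|_{L^2}$. Our kernel is covariant under rotations and dilations, so $q\mapsto\omega(q,\cdot)$ is continuous into $L^2$ for $q\ne0$, with constant norm. At an arbitrarily small cost in norm we may restrict $\log(|q+\sum k_i|/|q|)$ to a bounded interval.

Now apply \eqref{localize} with $\theta_s=\theta(\log|q|-s)$. Here $\theta$ is continuous, equals $1$ on a long interval, and vanishes at distance more than $1$ from it. We take $\theta_s^+$ to be the indicator of a correspondingly enlarged interval.

The new kernel is a continuous, compactly supported function of $q$ with values in $L^2$. It is therefore a uniform limit of finite sums $\sum_j\alpha_j(q)\omega_j(k)$, where each $\alpha_j$ is the Fourier transform of a function in $C_c^\infty$. Such an operator is translation covariant and has finite range in the position of the electron. Apply \eqref{localize} again, with $\theta_s$ the indicator of a translate of a large cube in position space. The resulting operator is Hilbert-Schmidt. All the losses were arbitrarily small, so the lemma follows.
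\end{proof}

\subsection{The lower bound on the radius}

\begin{prop}\label{upper}
$\gr\gamma\le1/R$.
\end{prop}

\begin{proof}
The operator $(T^m)^*\otimes1$ maps $\HH\otimes\Sym^N\hh$ into $\HH\otimes\Sym^{N-m}\hh$. Remove the photons $m$ at a time in \eqref{Xn}. By Lemma \ref{meanfield},
\[
 \gr X(\cdot,\rho)\le|(T^m)^*|_\infty^{2/m}\le\sup_{\|v\|\le1}\|T(v)^m\|^{2/m}.
\]
Letting $m\to\infty$ and using Lemma \ref{classical} gives $\gr X(\cdot,\rho)\le1/R$ for $0<\rho<2$.

Fix $\kappa>1/R$ and a small $\delta>0$. On the line $\operatorname{Re}\rho=\delta$ we have $|X_n(\rho)|\le X_n(\delta)$ by Lemma \ref{square}. Decomposing into primitives gives $\widehat F=1-1/X$. So by Lemma \ref{series}, $|G_n(\rho)|\le C_\delta\kappa^nn!$ on the part of this line inside the disc of \eqref{G}. On the whole disc $|G_n(\rho)|\le C^nn!$, and we may take $C\ge\kappa$.

Apply the two constants theorem to the part of the disc where $\operatorname{Re}\rho<\delta$. Seen from $|\rho|\le\delta$, the circular part of its boundary has harmonic measure at most $\epsilon(\delta)$, where $\epsilon(\delta)\to0$ as $\delta\to0$. Hence
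\[
 |G_n(\rho)|\le C_\delta\,\kappa_\delta^n\,n!\quad(|\rho|\le\delta),\qquad\kappa_\delta=\kappa\,(C/\kappa)^{\epsilon(\delta)}.
\]
By Proposition \ref{anom} and Lagrange inversion, $\gamma_n=\sum_r r^{-1}[x^n\rho^{r-1}]G^r$. Cauchy's estimate on $|\rho|=\delta$ and \eqref{power} give $\gr\gamma\le\kappa_\delta$. Let $\delta\to0$ and then $\kappa\to1/R$.
\end{proof}

The two bounds agree, and we have our main result.

\begin{thm}\label{mainthm}
Let $\gamma_n$ be the contribution of the gauge set $(n,0,0)$ to the mass anomalous dimension of four-dimensional QED, in powers of $\alpha/\pi$. The radius of convergence of $\sum\gamma_nx^n/n!$ is $R$.
\end{thm}

\begin{proof}
Combine Propositions \ref{lower} and \ref{upper}.
\end{proof}

\section{An explicit zero mode}\label{explicit}

It remains to show that $R$ is finite. We use a potential of the symmetry type considered in \cite{IPZ}.

\begin{prop}\label{value}
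$1/4\le R\le24$.
\end{prop}

\begin{proof}
Take $\rho=1$. A zero mode satisfies $\psi=T_A\psi$ by Liouville's theorem. So it is $O(|y|^{-3})$ and lies in $L^{8/5}$, which embeds in $\HH$ by Sobolev's inequality. Then \eqref{oneloop} gives $1\le\|T_A\|\le2\|A\|$.

For the other bound put $r=|y|$ and $\tilde y=(y_2,-y_1,y_4,-y_3)$. Choose a constant spinor $u\ne0$ with $(\Gamma_1\Gamma_2+\Gamma_3\Gamma_4)u=0$. Then $\slashed\partial(\slashed yu)=4u$ and $\slashed\partial(\slashed{\tilde y}u)=0$. For functions $f,g,a$ of $r$,
\[
 (\slashed\partial+a\slashed{\tilde y})(f\slashed y+g\slashed{\tilde y})u
 =(4f+rf'+ar^2g)\,u+(g'/r-af)\,\slashed y\slashed{\tilde y}u.
\]
Both coefficients vanish for $a=6/(1+r^4)$, $g=(1+r^4)^{-3/2}$, and $f=-r^2g$. So $(\slashed p-\slashed A)\psi=0$ for
\[
 A=\frac{6i\,\tilde y}{1+r^4},\qquad\psi=\frac{\slashed{\tilde y}-r^2\slashed y}{(1+r^4)^{3/2}}\,u.
\]
Again $\psi\in L^{8/5}$, so $1$ is an eigenvalue of $T_A$ on $\HH$. An integration by parts gives
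\[
 \int|\nabla A|^2=2\pi^2\int_0^\infty a'(r)^2r^5\,dr=288\pi^2\int_0^\infty\frac{s^2\,ds}{(1+s)^4}=96\pi^2.
\]
Thus $\|A\|^2=24$, and Lemma \ref{classical} gives $R\le24$.
\end{proof}

\begin{cor}
For every $R'>24$ there are infinitely many $n$ with $|\gamma_n|>n!/(R')^n$. In particular the gauge sets of the mass anomalous dimension are not bounded by any exponential in the loop number.
\end{cor}

We do not know the exact value of $R$. Note that $n!/24^n$ first exceeds $1$ at $n=63$. If $R$ is close to $24$, the divergence need leave no trace at the orders which can be computed.

\section{The complete quenched series}\label{complete}

Different gauge sets could still cancel each other. In this section we show that this can happen only for exceptional charges. We consider two series, each of which contains all quenched graphs. Their existence order by order is the standard renormalizability of QED, see \cite{FHRW}.

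For the first, take two photons and two fermions with charge vectors $e_1,e_2\in\RR^2$. Let $\gamma_{k,m,m'}$ be the contribution of the gauge set $(k,m,m')$ to the mass anomalous dimension, so that $\gamma_{n,0,0}=\gamma_n$. The quenched anomalous dimension of $\bar\psi_2\psi_1$ is
\begin{equation}\label{twophoton}
 \sum_{n\ge1}x^n\sum_{k+m+m'=n}\gamma_{k,m,m'}\,(e_1\cdot e_2)^k|e_1|^{2m}|e_2|^{2m'}.
\end{equation}

For the second, take one photon and two fermions of the same positive mass, with charges $e$ and $ze$. Consider the renormalized quenched two-particle Green function in Feynman gauge. It is the sum of all graphs with one open line of each species and no closed loop. Each line carries its own real counterterms, which depend only on its own charge. Integrating against test spinors gives a series
\begin{equation}\label{twoline}
 \sum_{n\ge0}e^{2n}\,\mathcal G_n(z),
\end{equation}
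where $\mathcal G_n$ is a polynomial of degree at most $2n$.

\begin{lemma}\label{remez}
Let $p_n$ be polynomials on $\RR^d$ of degree $O(n)$, and let $c_n$ be one of the coefficients of $p_n$. If $\sum c_nx^n$ diverges factorially, then so does $\sum p_n(z)x^n$ for almost every $z$.
\end{lemma}

\begin{proof}
Suppose the growth rate is $0$ on a subset of a cube $\Omega$ of measure $2\mu>0$. For any $\eta>0$ we then have $|p_n|\le\eta^nn!$ for all large $n$ on a fixed set $\Omega'\subset\Omega$ of measure $\mu$. The Remez inequality of \cite{BG} states that
\[
 \sup_\Omega|p|\le(4d|\Omega|/|\Omega'|)^{\deg p}\sup_{\Omega'}|p|.
\]
The coefficients of $p$ are at most $C_\Omega^{\deg p}\sup_\Omega|p|$. So $|c_n|\le(C\eta)^nn!$ for large $n$, with $C$ independent of $\eta$. This is a contradiction.
\end{proof}

\begin{thm}\label{generic}
\begin{enumerate}
\item The series \eqref{twophoton} diverges factorially for almost all $(e_1,e_2)$.
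\item There are test spinors in $C_c^\infty$ for which the series \eqref{twoline} in $e^2$ diverges factorially for almost all real $z$.
\end{enumerate}
\end{thm}

\begin{proof}
For the first part apply Lemma \ref{remez} with $c_n=\gamma_n$ and the variables $e_1\cdot e_2$, $|e_1|^2$, $|e_2|^2$. The map from the charges to these variables is a submersion almost everywhere, so null sets pull back to null sets.

For the second let $S_m=(\slashed p-im)^{-1}$. By Proposition \ref{value} some $A_0\in C_c^\infty$ has a zero mode. Let $\chi\in C_c^\infty$ equal $1$ on its support. The compact operators $\chi S_m\slashed A_0$ on $L^2$ converge in norm as $m\to0$, and the limit has the eigenvalue $1$. So $S_m\slashed A_0$ has a nonzero eigenvalue for small $m$. After rescaling $A_0$, this holds at the given mass. By density there are $f,g\in C_c^\infty$ for which $\langle f,(1-sS_m\slashed A_0)^{-1}S_mg\rangle$ has a pole in $s$. Hence
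\[
 \limsup_n\big|\langle f,(S_m\slashed A_0)^nS_mg\rangle\big|^{1/n}>0.
\]

Multiply the photon propagator by $(1+k^2/\Lambda^2)^{-3}$, and regard it as the covariance of a real Gaussian field $A$. The first fermion line, with its counterterms and tested on $f$ and $g$, is a series $\sum e^nY_n$. Here $Y_n$ is a polynomial of degree $n$ in $A$. Counterterms carry extra powers of $e$, so its top degree part is $\langle f,(S_m\slashed A)^nS_mg\rangle$.

The adjoint of $\slashed p-\slashed A-im$ is $-\Gamma_5(\slashed p-\slashed A-im)\Gamma_5$. So, tested on $-\Gamma_5g$ and $\Gamma_5f$, the second line is $\sum(ze)^n\overline{Y_n}$. Therefore $[z^n]\mathcal G_n=\lim_{\Lambda\to\infty}\mathbb E|Y_n|^2$. Project $Y_n$ onto the $n$th Wiener chaos, which depends only on its top degree part, and apply Cauchy-Schwarz. In the limit we get
\[
 [z^n]\mathcal G_n\ge n!\,\frac{|\langle f,(S_m\slashed A_0)^nS_mg\rangle|^2}{\big(\int|\nabla A_0|^2\big)^n}.
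\]
Lemma \ref{remez} completes the proof.
\end{proof}

The theorem does not identify the exceptional charges, and equal charges may be among them. At a vector vertex the sum of the crossed ladders is an indefinite form, so Lemma \ref{square} is also unavailable for the magnetic moment. If the quenched series does converge in either case, the reason must be something more special than the gauge invariance of each gauge set.

\begin{thebibliography}{99}
\bibitem{ARS} C. Alexandrou, R. Rosenfelder, and A. W. Schreiber. Non-perturbative mass renormalization in quenched QED from the worldline variational approach. arXiv:hep-th/0003253.
\bibitem{A} N. Aronszajn. A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order. \emph{J. Math. Pures Appl.} 36 (1957), 235--249.
\bibitem{BK} E. B. Bogomolny and Yu. A. Kubyshin. Asymptotic estimates for graphs with a fixed number of fermion loops in quantum electrodynamics. \emph{Sov. J. Nucl. Phys.} 34 (1981), 853.
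\bibitem{BG} Yu. A. Brudnyi and M. I. Ganzburg. On an extremal problem for polynomials in $n$ variables. \emph{Math. USSR Izv.} 7 (1973), 345--356.
\bibitem{C} P. Cvitanovi\'c. Asymptotic estimates and gauge invariance. \emph{Nucl. Phys. B} 127 (1977), 176.
\bibitem{DS} G. V. Dunne and C. Schubert. Multiloop information from the QED effective Lagrangian. arXiv:hep-th/0409021.
\bibitem{FHRW} J. Feldman, T. Hurd, L. Rosen, and J. Wright. \emph{QED: A Proof of Renormalizability}. Lecture Notes in Physics 312, Springer, 1988.
\bibitem{Ge} P. G\'erard. Description du d\'efaut de compacit\'e de l'injection de Sobolev. \emph{ESAIM Control Optim. Calc. Var.} 3 (1998), 213--233.
\bibitem{HMS} I. Huet, D. G. C. McKeon, and C. Schubert. Euler-Heisenberg lagrangians and asymptotic analysis in 1+1 QED, part 1: Two-loop. arXiv:1010.5315.
\bibitem{HRS} I. Huet, M. Rausch de Traubenberg, and C. Schubert. Asymptotic behaviour of the QED perturbation series. arXiv:1707.07655.
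\bibitem{IPZ} C. Itzykson, G. Parisi, and J.-B. Zuber. Asymptotic estimates in quantum electrodynamics. \emph{Phys. Rev. D} 16 (1977), 996.
\bibitem{JP} R. Jost and A. Pais. On the scattering of a particle by a static potential. \emph{Phys. Rev.} 82 (1951), 840.
\bibitem{KY} D. Kreimer and K. Yeats. Recursion and growth estimates in renormalizable quantum field theory. \emph{Commun. Math. Phys.} 279 (2008), 401--427.
\bibitem{La} B. Lautrup. On high order estimates in QED. \emph{Phys. Lett. B} 69 (1977), 109--111.
\bibitem{LNR} M. Lewin, P. T. Nam, and N. Rougerie. Derivation of Hartree's theory for generic mean-field Bose systems. \emph{Adv. Math.} 254 (2014), 570--621.
\bibitem{LT} E. H. Lieb and L. E. Thomas. Exact ground state energy of the strong-coupling polaron. \emph{Commun. Math. Phys.} 183 (1997), 511--519.
\bibitem{LY} M. Loss and H.-T. Yau. Stability of Coulomb systems with magnetic fields III. \emph{Commun. Math. Phys.} 104 (1986), 283--290.
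\bibitem{MNRS} J. Magnen, F. Nicol\`o, V. Rivasseau, and R. S\'en\'eor. A Lipatov bound for $\phi^4_4$ Euclidean field theory. \emph{Commun. Math. Phys.} 108 (1987), 257--289.
\bibitem{V} S. Volkov. Calculating the five-loop QED contribution to the electron anomalous magnetic moment: Graphs without lepton loops. arXiv:1909.08015.
\bibitem{Y} K. Yeats. \emph{Growth estimates for Dyson-Schwinger equations}. PhD thesis, Boston University, 2008. arXiv:0810.2249.
\end{thebibliography}

\end{document}
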